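\documentclass[oneside]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bT}{\mathbf{T}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
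\DeclareMathOperator{\End}{End}

\begin{document}

\title{On the rigidity of Shimura varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime, and let $X$ and $X'$ be the reductions modulo $p$ of two connected Shimura varieties of Hodge type, with $\Q$-simple adjoint groups and hyperspecial level at $p$. We prove that if $\dim X\ge2$, every isomorphism $X\simeq X'$ comes from characteristic $0$. This is an analogue of Mostow's rigidity theorem. In real rank at least two the same holds for every separable dominant morphism. For ball quotients, among them the Picard modular surfaces, we recover the basic locus from the tangent bundle, and use it to bring in a $p$-arithmetic group of higher rank.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $p$ be an odd prime, let $k$ be an algebraic closure of $\mathbb{F}_p$, and let $W=W(k)$. By a \emph{simple Shimura scheme} we mean a connected component $\sX$ of the integral canonical model over $W$ of a Shimura variety of Hodge type with $\Q$-simple adjoint group. The level is hyperspecial at $p$ and small away from $p$; any principal level $N\ge3$ will do. The special fiber $X$ is a smooth variety over $k$. The complex fiber is a quotient $\Gamma\backslash\sD$ of a bounded symmetric domain, and the rank of $\sD$ is called the \emph{rank} of $\sX$. Our result says that the abstract variety $X$ determines $\sX$.

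\begin{thmA}
Let $\sX$ and $\sX'$ be simple Shimura schemes, with $\dim X\ge2$.

(i) Every isomorphism of $k$-varieties $X\simeq X'$ is the reduction of an isomorphism $\sX\simeq\sX'$. The map $\Aut(\sX/W)\to\Aut(X/k)$ is bijective.

(ii) Assume that $\sX$ has rank at least $2$. Let $U\subset X$ be an open set whose complement has codimension at least $2$. Then every separable dominant morphism $U\to X'$ is induced by a finite \'etale morphism $\sX\to\sX'$.

(iii) Assume that $\sX$ and $\sX'$ have rank $1$. Then every finite \'etale morphism $X\to X'$ is induced by a finite \'etale morphism $\sX\to\sX'$.
\end{thmA}

Thus $X$ determines the domain $\sD$ and the lattice $\Gamma$. Among projective $X$ of rank at least $2$, the function field $k(X)$ already does so. There is no lower bound on the odd prime $p$ in terms of the groups or the levels.

We give some background before turning to the proof. The reduction of a Shimura variety carries much that its complex fiber does not. De Shalit and Goren \cite{dSG} study this in detail for Picard modular surfaces at an inert prime. There one has Vollaard's configuration of supersingular Fermat curves, a foliation tangent to these curves, and inseparable maps between surfaces of different levels. All of it is constructed from the universal abelian scheme. One would like to know whether such structure is intrinsic to the variety, and which further maps exist in characteristic $p$. Theorem A shows that the variety remembers its uniformization, and that in higher rank every new dominant morphism is inseparable.

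Separability is needed, because of the Frobenius morphism. The partial Frobenius maps of Hilbert modular varieties and the link morphisms of Tian and Xiao \cite{TX} are further inseparable examples. Curves also behave differently. The Klein quartic is a Shimura curve with $168$ automorphisms, and its reduction modulo $3$ has $6048$ \cite{El}.

The closest earlier results known to us concern curves. Ihara \cite{Ih} characterized modular coverings by the splitting of the supersingular points. His idea that the supersingular locus gives access to a $p$-arithmetic group is the model for our Section 5. Xia \cite{Xi} and Krishnamoorthy \cite{Kr} lift curves carrying a versal $p$-divisible group, and \S\ref{formal} rests on the same principle. In those works the crystal or local system is part of the data, whereas here we must show that the variety determines it. The preprint \cite{Pos} treats a different question, the local rigidity of maps from curves to Siegel varieties. In characteristic $0$ our input is the superrigidity theorem of Margulis \cite{Ma}.

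\subsection*{A summary of the results}

Section 1 recalls the adjoint local systems and the adjoint crystal of $X$. Section 2 is local. We show that near a $\mu$-ordinary point the adjoint crystal is determined by its $F$-isocrystal. The lattice is recovered from the denominators of the horizontal sections.

Section 3 proves a lifting criterion (Theorem \ref{criterion}). A separable map which respects one adjoint $\ell$-adic local system lifts to $W$. In higher rank, superrigidity supplies the hypothesis, and part (ii) follows.

Lattices of rank one are not superrigid, and the last two sections get around this. Section 4 characterizes the basic locus of a ball quotient by the Harder--Narasimhan filtration of the tangent bundle along curves (Propositions \ref{inert} and \ref{split}). Section 5 deduces that the local system pulled back from $X'$ is invariant under Hecke correspondences at a prime above $p$. Its monodromy then extends to a lattice of higher rank, to which Margulis' theorem applies.

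\bigskip
\textbf{Notation}
\begin{itemize}
\item $W_\Q=W[1/p]$, and $\sigma$ is its Frobenius. We identify an algebraic closure of $W_\Q$ with $\C$.
\item Schemes over $W$ are denoted by script letters. The special and complex fibers of $\sX$ are $X$ and $X_\C$, and $n=\dim X$. Objects attached to $\sX'$ carry a prime.
\item $TX$ is the tangent bundle of $X$. If $\mathcal{E}$ is a vector bundle in characteristic $p$, then $\mathcal{E}^{(q)}$ is its pull-back by the $q$-power Frobenius.
\end{itemize}

\section{Shimura schemes and their adjoint realizations}

\subsection{Integral models}\label{models}

Let $G$ be the group of a Shimura datum of Hodge type, with $G^{ad}=\mathrm{Res}_{F/\Q}H$, where $F$ is totally real and $H$ is absolutely simple. Let $\cG$ be a reductive model of $G$ over $\Z_p$, and take the level to be $\cG(\Z_p)K^p$. We call $K^p$ \emph{small} if for some prime $\ell\ne p$ it acts trivially modulo $\ell$ (modulo $4$ if $\ell=2$) on a stable $\ell$-adic lattice in the symplectic representation.

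By Kisin \cite{Ki1}, $\sX$ is smooth over $W$ and finite over a Siegel moduli scheme, from which it inherits an abelian scheme $\mathcal{A}$. By Madapusi Pera \cite{MP}, it has a smooth compactification whose boundary is a relative normal crossings divisor. It also has a normal projective minimal compactification $\sX^*$, on which the Hodge line bundle $\omega$ is ample. The fibers of $\sX$ are geometrically connected. If $n\ge2$, the boundary of $\sX^*$ has codimension at least $2$ in each fiber.

By the theory of tame specialization \cite[XIII]{SGA1}, the maps of \'etale fundamental groups
\begin{equation}\label{pi1}
\pi_1(X)\longrightarrow\pi_1(\sX)\longleftarrow\pi_1(X_\C)=\widehat\Gamma
\end{equation}
are surjective, and are isomorphisms on maximal prime-to-$p$ quotients. Here $\Gamma\subset H(F)$ is arithmetic, hence Zariski dense in $G^{ad}$.

\subsection{The adjoint local systems}

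For $\ell\neq p$ the adjoint representation defines a $\overline\Q_\ell$-local system of Lie algebras on $\sX$,
\[
\g_\ell=\bigoplus_{\lambda:F\to\overline\Q_\ell}\g_\lambda .
\]
By (\ref{pi1}), its monodromy on $X$ is Zariski dense in $\prod_\lambda H_\lambda$. This remains true after pull-back by a dominant morphism from a smooth connected variety. In particular the $\g_\lambda$ are irreducible and pairwise non-isomorphic. If $K^p$ is small at $\ell$, the monodromy group of each $\g_\lambda$ is pro-$\ell$ and torsion-free.

\begin{thm}[Margulis {\cite[Chapter VIII, Theorem C]{Ma}}]\label{margulis}
Let $\mathfrak{S}$ be a finite set of places of $F$ containing the archimedean ones, with $\sum_{v\in\mathfrak{S}}\mathrm{rank}_{F_v}H\ge2$. Let $\Delta\subset H(F)$ be $\mathfrak{S}$-arithmetic, and let $J$ be a simple adjoint group over $\overline\Q_\ell$. Every homomorphism $\Delta\to J(\overline\Q_\ell)$ with Zariski dense image is induced by an embedding $\lambda:F\to\overline\Q_\ell$ and an isomorphism $H_\lambda\simeq J$.
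\end{thm}

\subsection{The adjoint crystal}\label{crystal}

Kisin's de Rham tensors \cite[2.3.9]{Ki1} define a $\cG$-torsor with connection on $\sX$. Twisting $\Lie\cG^{ad}$ by it gives a bundle of Lie algebras $\g_{dR}$ with a connection and a Hodge filtration, and hence a crystal $\g_{cr}$ on $X$. The isocrystal $\g_{cr}[1/p]$ is a direct summand of $\End(H^1_{cr}(\mathcal{A}))[1/p]$. It carries a Frobenius $\varphi$ and an action of $F\otimes\Q_p$, and it is overconvergent \cite{Et,Ke1}.

Let $\cG^\sharp$ be the product of those $\Z_p$-simple factors of $\cG^{ad}$ on which the Hodge cocharacter $\mu$ is non-trivial. Let $\g^\sharp_{dR}$ and $\g^\sharp_{cr}$ be the corresponding summands. The Kodaira--Spencer map is an isomorphism
\begin{equation}\label{KS}
T\sX\simeq\g^\sharp_{dR}/\mathrm{Fil}^0 .
\end{equation}

The variety $X$, the sheaves $\g_\lambda$ and the isocrystal $\g_{cr}[1/p]$ descend to a finite field, and are pure of weight $0$. Let $x$ be a point over a finite field. By \cite[Corollary 2.3.1]{Ki2}, its $\ell$-adic and crystalline Frobenius elements are geometrically conjugate to a single element of $G(\Q)$. So there is a $t_x\in F$ such that Frobenius has trace $\lambda(t_x)$ on $\g_\lambda$. For $v:F\to\overline\Q_p$, it has trace $v(t_x)$ on the $v$-component $\g_v$ of $\g_{cr}\otimes\overline\Q_p$.

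\section{Local structure at a $\mu$-ordinary point}

\subsection{Horizontal sections}

Choose a Borel pair of $\cG^\sharp$ over $\Z_p$, with maximal torus $T$, and take $\mu$ dominant. Choose generators $e_\beta$ of the root spaces over $W$, and let $\Psi$ be the set of roots $\beta$ with $\langle\beta,\mu\rangle=-1$.

By Wortmann \cite{Wo}, the $\mu$-ordinary locus is open and dense. At a $k$-point $x$ of it we may identify $\g^\sharp_{cr,x}$ with $\Lie\cG^\sharp_W$ so that
\[
\varphi_x=\sigma\circ\mathrm{Ad}\,\mu(p).
\]
Thus $\varphi_x(e_\beta)=p^{\langle\beta,\mu\rangle}e_{\sigma\beta}$, up to a unit.

We use Faltings' description of the universal deformation \cite[\S1.5, 2.3.5]{Ki1}. The ring $\widehat{\mathcal{O}}_{\sX,x}$ is $W[[t]]=W[[t_\beta:\beta\in\Psi]]$, with $\sigma(t_\beta)=t_\beta^p$. The value of $\g^\sharp_{cr}$ on it is $\g^\sharp_{cr,x}\otimes W[[t]]$, with
\[
\varphi=u\circ(\varphi_x\otimes\sigma),\qquad u=\prod_{\beta\in\Psi}u_\beta(t_\beta),
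\]
where the $u_\beta$ are the root homomorphisms.

Let $\nu$ be the average of the $\sigma$-conjugates of $\mu$. It defines the slope grading of $\varphi_x$, and is non-trivial on every simple factor of $\cG^\sharp_W$. Let $L$ be its centralizer. Let $N$ be the unipotent group with roots $\langle\beta,\nu\rangle<0$, and $\mathfrak{n}=\Lie N$. The roots of $N$ are negative, and they include $\Psi$. Put
\[
\fa_\Q=\mathfrak{n}_{W_\Q}/[\mathfrak{n}_{W_\Q},\mathfrak{n}_{W_\Q}],
\]
and let $\fa\subset\fa_\Q$ be the lattice spanned by the images $\bar e_\beta$ of the root vectors of $N$.

Let $g\in GL(\g^\sharp_{cr,x})(W_\Q[[t]])$ be the fundamental solution of the connection, with $g(0)=1$. As $\varphi$ is horizontal,
\[
g=u\cdot\Phi(g),
\]
where $\Phi$ conjugates the coefficients by $\varphi_x$ and sends $t_\beta$ to $t_\beta^p$. This is Dwork's trick. It follows that $g=u\,\Phi(u)\,\Phi^2(u)\cdots$ lies in $N(W_\Q[[t]])$. Its image in the abelianization of $N$ is
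\[
y=\sum_{i\ge0}\sum_{\beta\in\Psi}\varphi_x^i(\bar e_\beta)\,t_\beta^{p^i}\ \in\ \fa_\Q[[t]].
\]
Let $Y_m\subset\fa_\Q$ be the $W$-span of the coefficients of $y$ of total degree at most $m$. It is unchanged by a change of variables in $W[[t]]$ which fixes the origin.

\begin{lem}\label{denominators}
For all large $i$ we have $Y_{p^i}=\varphi_x^i(\fa)$. These lattices exhaust $\fa_\Q$.
\end{lem}

\begin{proof}
Let $\fa_\Psi$ be the span of the $\bar e_\beta$ with $\beta\in\Psi$. Then
\[
\varphi_x^{-i}(Y_{p^i})=\sum_{j=0}^i\varphi_x^{-j}(\fa_\Psi).
\]
Every root $\beta$ of $N$ has $\langle\beta,\mu\rangle\in\{0,-1\}$. Hence $\varphi_x^{-1}(\fa)\subset\fa$, and the sum lies in $\fa$. Conversely, given such a $\beta$, let $j\ge0$ be minimal with $\sigma^j\beta\in\Psi$. Then $\varphi_x^j(e_\beta)$ is a unit times $e_{\sigma^j\beta}$, so $\bar e_\beta\in\varphi_x^{-j}(\fa_\Psi)$. The last assertion holds because the slopes of $\varphi_x$ on $\fa_\Q$ are negative.
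\end{proof}

\subsection{The isocrystal determines the crystal}

The next proposition is in the spirit of the description of deformation spaces by lattices in $\mathfrak{n}$, for which see \cite{CS,DvH}. We give a direct proof.

\begin{prop}\label{local}
Let $x\in X(k)$ and $x'\in X'(k)$ be $\mu$-ordinary, and fix a $k$-isomorphism $\widehat{\mathcal{O}}_{X',x'}\simeq\widehat{\mathcal{O}}_{X,x}$. Let $\alpha:\g^\sharp_{cr}[1/p]\simeq\g'^\sharp_{cr}[1/p]$ be an isomorphism of crystals up to isogeny over this ring, respecting Frobenius and the bracket. Then its fiber $\alpha_x$ maps $\g^\sharp_{cr,x}$ onto $\g'^\sharp_{cr,x'}$.
\end{prop}

\begin{proof}
Use $\alpha_x$ to identify the two Lie algebras over $W_\Q$. Then $\cG^\sharp_W$ and $\cG'^\sharp_W$ become two models of one adjoint group. They share $\varphi_x$, hence also $\nu$, the generic fibers of $L$ and $N$, and $\fa_\Q$.

Lift the isomorphism of local rings to an isomorphism $W[[t']]\simeq W[[t]]$ fixing the origin. Since $\alpha$ is horizontal, $\alpha=g'g^{-1}$. So $g'g^{-1}\in N(W[[t]][1/p])$, and the coefficients of $y'-y$ all lie in one lattice of $\fa_\Q$. For large $m$ that lattice is contained in both $Y_m$ and $Y'_m$, and therefore $Y_m=Y_m'$. Lemma \ref{denominators} gives
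\[
\fa=\fa'.
\]

The group $L_{W_\Q}$ acts faithfully on $\fa_\Q$. Indeed, $\mathfrak{n}$ is generated by an $L$-stable complement to $[\mathfrak{n},\mathfrak{n}]$. An element acting trivially on $\fa_\Q$ therefore acts trivially on $\mathfrak{n}$, and by duality on the opposite nilradical. These two generate the Lie algebra.

The stabilizer of $\fa$ in $L(W_\Q)$ is thus bounded. It contains the maximal bounded subgroups $L(W)$ and $L'(W)$, so $L=L'$ as group schemes over $W$. In particular $T$ is a maximal torus of both models.

Let $\beta$ be the negative of a simple root. If $\beta$ is a root of $L$, the two root lattices of weight $\beta$ agree because $L=L'$. If not, they map isomorphically onto the $\beta$-weight space of $\fa=\fa'$, and again agree. The two models therefore have a common pinning, and they coincide by the isomorphism theorem for pinned reductive groups.
\end{proof}

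\section{Lifting morphisms to characteristic $0$}

\subsection{The lifting criterion}

In this section $n\ge2$, the open set $U\subset X$ has complement of codimension at least $2$, and $f:U\to X'$ is dominant. By purity, $\pi_1(U)=\pi_1(X)$.

\begin{thm}\label{criterion}
Assume that for some $\ell\ne p$ and some $\lambda,\lambda'$ there is an isomorphism of local systems of Lie algebras $\g_\lambda|_U\simeq f^*\g'_{\lambda'}$. Then $\dim X'=n$. If $f$ is separable, it is induced by a finite \'etale morphism $\sX\to\sX'$.
\end{thm}

\subsection{Proof of Theorem \ref{criterion}}

\subsubsection{From local systems to isocrystals}

Descend $U$ and $f$ to a finite field $\mathbb{F}_Q$. By Schur's lemma the given isomorphism is unique, so it too descends. Hence $\lambda(t_x)=\lambda'(t'_{f(x)})$ for all points $x$ of $U$ over finite extensions of $\mathbb{F}_Q$.

The summands of $\g_\ell$ are irreducible and pairwise non-isomorphic, so by Chebotarev's theorem the $t_x$ generate $F$. Likewise the $t'_{f(x)}$ generate $F'$. We may therefore identify $F$ with $F'$ so that $t_x=t'_{f(x)}$. By Chebotarev's theorem again,
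\begin{equation}\label{elliso}
\g_\lambda|_U\simeq f^*\g'_\lambda\quad\text{for every }\lambda:F\to\overline\Q_\ell .
\end{equation}

We pass to isocrystals by the usual argument for companions, cf. \cite{Ke3}. Identify $\overline\Q_p$ with $\overline\Q_\ell$, and let $v$ correspond to $\lambda$. For a lisse sheaf or an overconvergent $F$-isocrystal on $U$ which is pure of weight $0$, the order of the pole of its $L$-function at $Q^{-n}$ is the multiplicity of the eigenvalue $1$ of Frobenius on the geometric $H^0$ of its dual. This follows from the trace formula, Poincar\'e duality and the theory of weights; see \cite{Ke2} for isocrystals. Apply it to
\[
\End(\g),\qquad\Hom(\g,f^*\g'),\qquad\Hom(\textstyle\bigwedge^2\g,f^*\g').
\]
The $\lambda$-adic and $v$-adic versions have the same $L$-functions. On the $\lambda$-adic side all three poles are simple. For the third we use that the adjoint representation of a simple group occurs exactly once in its exterior square.

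The first pole, applied to the semisimplification of $\g_v$, shows that $\g_v$ is irreducible. The other two show that the spaces of morphisms $\g_v\to f^*\g'_v$ and $\bigwedge^2\g_v\to f^*\g'_v$ are one-dimensional. So the $F\otimes\Q_p$-linear morphisms $\g_{cr}[1/p]\to f^*\g'_{cr}[1/p]$ form a free module of rank one. A generator is an isomorphism, and respects the bracket up to a unit of $F\otimes\Q_p$. Rescaling it, we get an isomorphism of Lie algebras in $F$-isocrystals on $U$,
\[
\alpha:\g_{cr}[1/p]\simeq f^*\g'_{cr}[1/p].
\]

At a $\mu$-ordinary point the sum of the positive slopes of $\g_{cr}$ is $\sum_{\beta>0}\langle\beta,\mu\rangle=n$. As $f$ is dominant, $\dim X'=n$. Moreover $\alpha$ respects the $\sharp$-parts, since these are the sums of the $\Q_p$-simple factors having a non-zero generic slope.

\subsubsection{From isocrystals to a formal lift}\label{formal}

Assume from now on that $f$ is separable, hence generically \'etale. By Proposition \ref{local}, $\alpha_x$ identifies the $\sharp$-lattices for all $k$-points $x$ of a dense open set. If the matrix of $\alpha$ or of $\alpha^{-1}$ on a smooth affine lift had a denominator, so would its fiber at a general $k$-point. Hence
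\[
\alpha:\g^\sharp_{cr}|_U\simeq f^*\g'^\sharp_{cr}
\]
is an isomorphism of crystals. An adjoint group scheme is closed in the general linear group of its Lie algebra. So $\alpha$ also identifies the associated group schemes, on any smooth lift of $U$.

The Hodge parabolic at a $k$-point $x$ is the reduction of $\cG^\sharp(W)\cap\varphi_x^{-1}\cG^\sharp(W)\varphi_x$. Thus $\alpha$ respects the Hodge parabolics modulo $p$. By (\ref{KS}), $f$ is \'etale.

Let $\mathfrak{U}$ be the formal completion of $\sX$ along $U$. Locally on $\mathfrak{U}$, a lift $\hat f$ of $f$ gives, through $\alpha$, a second parabolic subgroup: the pull-back of the Hodge parabolic of $\sX'$. Suppose that it agrees with the Hodge parabolic of $\sX$ modulo $p^m$. Their difference modulo $p^{m+1}$ is a section of $\g^\sharp_{dR}/\mathrm{Fil}^0$ on $U$. Changing $\hat f$ by $p^m\xi$, with $\xi\in f^*TX'$, changes this section by the Kodaira--Spencer image of $\xi$. By (\ref{KS}) for $\sX'$, exactly one $\xi$ makes it vanish. By uniqueness the local solutions glue, and we obtain an \'etale morphism $\hat f$ from $\mathfrak{U}$ to the $p$-adic completion of $\sX'$.

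\subsubsection{Algebraization}

Let $\mathscr{U}=\sX^*-(X^*-U)$. Its $p$-adic completion is $\mathfrak{U}$, and its complement in $\sX^*$ has codimension at least $3$. Let $\mathcal{M}$ be the reflexive extension to $\sX^*$ of a power of $\Omega^n_{\sX/W}$. It has depth at least $2$ at all points of codimension at least $2$. By Grothendieck's finiteness theorem \cite[VIII, 2.3]{SGA2}, $H^0(\mathscr{U},\mathcal{M})$ and $H^1(\mathscr{U},\mathcal{M})$ are finite $W$-modules. Passing to the limit in
\[
0\to H^0(\mathscr{U},\mathcal{M})/p^m\to H^0(\mathscr{U},\mathcal{M}/p^m)\to H^1(\mathscr{U},\mathcal{M})[p^m]\to0
\]
shows that every pluricanonical form on $\mathfrak{U}$ is algebraic.

By the theorem of Baily and Borel, every rational function on $\sX'$ is a ratio of pluricanonical forms. So $\hat f^*$ embeds the function field of $\sX'$ in that of $\sX$. A rational function lying in $\widehat{\mathcal{O}}_{\sX,x}$ lies in $\mathcal{O}_{\sX,x}$. We thus get a morphism $\tilde f:\mathscr{V}\to\sX'$, defined and \'etale on an open set $\mathscr{V}\subset\sX$ containing $U$. The closure in $\sX^*$ of a horizontal divisor has a special fiber of dimension $n-1$, which must meet $U$. Hence $\sX-\mathscr{V}$ has codimension at least $2$.

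On a smooth $W$-scheme, abelian schemes extend across closed sets of codimension at least $2$. See \cite[V.6.8]{FC} for the generic fiber and \cite[Corollary 4]{VZ} for the rest. So $\tilde f^*\mathcal{A}'$ extends to $\sX$, with its polarization and level structure. Since $\sX$ is normal and $\sX'$ is finite over the Siegel moduli scheme, $\tilde f$ extends to $\sX$. The extension is \'etale, because its Jacobian is invertible in codimension one.

It remains to show that $\tilde f$ is proper. By (\ref{elliso}) and (\ref{pi1}), $\g_\ell\simeq\tilde f^*\g'_\ell$ on $\sX$. Let $R$ be a discrete valuation ring, and let $z$ be a point of $\sX$ over its fraction field whose image extends to $\sX'(R)$. Then $z^*\g_\ell$ is unramified. The monodromy operator of $\mathcal{A}_z$ is therefore a central nilpotent element of $\Lie G$, so it vanishes. Hence $\mathcal{A}_z$ has potentially good reduction. As $\sX$ is finite over the Siegel moduli scheme, $z$ extends after a finite extension of $R$. So $\tilde f$ is proper, hence finite. \qed

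\subsection{Proof of Theorem A(ii)}\label{higher}

Choose $\ell$ at which the level of $\sX'$ is small, and any $\lambda'$. The local system $\V=f^*\g'_{\lambda'}$ has pro-$\ell$ monodromy, so by (\ref{pi1}) it extends to $\sX$. On $X_\C$ it gives a homomorphism
\begin{equation}\label{rho}
\rho:\Gamma\longrightarrow H'_{\lambda'}(\overline\Q_\ell)
\end{equation}
with Zariski dense image. If $\sX$ has rank at least $2$, Theorem \ref{margulis} gives an isomorphism of local systems of Lie algebras $\g_\lambda\simeq\V$ on $X_\C$. By (\ref{pi1}) it holds on $\sX$, hence on $U$. Theorem \ref{criterion} applies. \qed

\section{The special fiber of a ball quotient}

\subsection{A covering of PEL type}

From now on $\sX$ has rank one and $n\ge2$. The simply connected covering of $H$ is then $SU(D,*)$, where $D$ is a central simple algebra of degree $n+1$ over a CM extension $E/F$. Its signature is $(n,1)$ at one real place, and it is definite at the others. The group of unitary similitudes belongs to a PEL datum unramified at $p$, in which the signs at the definite places may be prescribed, cf. \cite[I.7]{HT}. By the construction and the uniqueness of integral canonical models \cite[\S3.4]{Ki1}, there is a finite \'etale Galois covering
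\[
\sS\longrightarrow\sX
\]
by a connected component of this PEL moduli scheme, which on complex points is the natural map between quotients of $\sD$. In what follows $\mathcal{A}$ is the universal abelian scheme on $\sS$.

After Morita equivalence, the de Rham homology of $\mathcal{A}$ is a sum of bundles $\cH_\tau$ of rank $n+1$, indexed by the embeddings $\tau:E\to W_\Q$. The $\tau$-part of $\Lie\mathcal{A}$ has rank $n$ for one embedding $\tau_0$, rank $1$ for its conjugate $\tau_1$, and rank $0$ or $n+1$ otherwise. As in \cite{dSG}, we denote the duals of the first two parts by $\cP$ and $\cL$. Then
\[
TS\simeq\cP^\vee\otimes\cL^{-1}.
\]

Let $\p$ be the prime of $F$ defined by $\tau_0$, and $q=p^b$ its norm. We call $\sX$ \emph{inert} or \emph{split} according to the behavior of $\p$ in $E$. In the split case we choose the signs so that the $p$-divisible group $\mathfrak{G}$ at the prime defined by $\tau_1$ is one-dimensional. It is then an $\mathcal{O}_{F_\p}$-module of height $n+1$, as in \cite{HT}. By a \emph{$\p$-isogeny} we mean a quasi-isogeny which is an isomorphism away from $\p$, and which respects the endomorphisms, the polarization and the level structure.

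\subsubsection{Stratification}\label{strata}

There is one Ekedahl--Oort stratum of each codimension, and their closures form a chain
\[
S=S_0\supset S_1\supset\dots\supset S_n .
\]
The cusps, if there are any, are $\mu$-ordinary, so $S_1$ is projective. By Boxer's construction of Hasse invariants \cite{Bo}, $S_{j}$ is the zero set of a section of a positive power of $\omega$ on the closure of $S_{j-1}$ in $S^*$. We write
\[
C=S_{n-1},\qquad\Sigma=S_n,
\]
and denote the basic locus by $S_{bas}$.

\subsubsection{Dieudonn\'e modules}

Over a perfect $S$-scheme let $M_0$ and $M_1$ be the components at $\tau_0$ and $\tau_1$ of the covariant Dieudonn\'e module. At the other embeddings $V$ is an isomorphism or $p$ times one. Dividing $V^b$ by the resulting power of $p$ gives a $\sigma^{-b}$-linear operator $\bV$ on $M=M_0\oplus M_1$. It preserves the two summands in the split case and exchanges them in the inert case. Put $\bF=p\bV^{-1}$.

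The bundles $\cH_i=M_i/pM_i$ are dual to each other, and the two components of $\bV M/pM$ give exact sequences
\begin{equation}\label{hodge}
0\to\cL\to\cH_0\to\cP^\vee\to0,\qquad0\to\cP\to\cH_1\to\cL^{-1}\to0 .
\end{equation}

\subsection{Slopes of the tangent bundle}

By a \emph{curve in} $X$ we mean a non-constant map from a smooth projective connected curve $B$. We work on the perfection of $B$, where Harder--Narasimhan filtrations exist by \cite[Theorem 2.7]{La}. For a vector bundle $\mathcal{E}$ let $\mathcal{E}^+$ be its part with positive slopes. It contains every sub-bundle whose slopes are positive. It has the largest degree among the sub-bundles of $\mathcal{E}$, and lies in every sub-bundle of that degree.

Let $B$ be a curve in $S$. The conjugate filtration gives $\deg\cH_{\sigma\tau}=p\deg\cH_\tau$, so every $\cH_\tau$ has degree $0$. Hence $\deg\cP=\deg\cL$, and this number is positive because $\omega$ is ample. Put
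\[
d=\deg\cL,\qquad r=\mathrm{rank}\,(\cP^\vee)^+,\qquad a=\deg\,(\cP^\vee)^+ .
\]
These numbers depend only on the restriction of the tangent bundle to $B$. Indeed $\deg TS=-(n+1)d$, and $(\cP^\vee)^+\otimes\cL^{-1}$ is the part of $TS$ with slopes greater than $-d$. They are therefore defined for curves in $X$ as well. Both $r$ and $a/d$ are unchanged by finite coverings of $B$ and by \'etale maps of the ambient variety.

\subsection{The inert case}\label{RZ}

Put $\bT=\bV^{-1}\bF$. A point is basic if and only if $\bT$ stabilizes a lattice in $M_0[1/p]$. Fix $x_0\in S_{bas}(k)$, and let $\cN$ be the perfection of the Rapoport--Zink space of $\p$-isogenies with source $\mathcal{A}_{x_0}$. We use the following known facts.

\begin{itemize}
\item The map from $\cN$ to the perfection of $S_{bas}$ has open and closed image. Over its image it is a torsor under the discrete group of $\p$-isogenies from $\mathcal{A}_{x_0}$ to itself \cite[Theorem 6.30]{RZ}.
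\item $\cN$ is a locally finite union of closed subschemes $\cN_\Lambda$, each the perfection of a smooth irreducible projective variety. A non-empty intersection of two of them is again one of them. Their chains under inclusion are the simplices of a Bruhat--Tits building.
\item On $\cN_\Lambda$ there is a constant lattice $\Lambda_0=\bT\Lambda_0$ with $p\Lambda_0\subset M_0\subset\Lambda_0$, and $M_0=\bT M_0$ at only finitely many points.
\item $S_{bas}$ is a union of Ekedahl--Oort strata and has dimension $\lfloor n/2\rfloor$. In particular $C\subset S_{bas}$.
\end{itemize}
For $F=\Q$ the last three are due to Vollaard and Wedhorn \cite{Vo,VW}. For general $F$ see \cite{Cho,GHN}; the perfect scheme $\cN$ depends only on the lattices $M$, by \cite[Proposition 3.11]{Zh}.

The use of the positive part of the Lie algebra in the next proof is suggested by the work of R\"ossler and Yuan, see \cite{Yu}.

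\begin{prop}\label{inert}
For a curve $B$ in $S$ we have $(q-1)a\le d$, with equality if and only if $B$ maps to $S_{bas}$. In that case $\g_\ell$ has finite monodromy on $B$.
\end{prop}

\begin{proof}
By (\ref{hodge}), $\cH_0^+$ is the pre-image of $(\cP^\vee)^+$. It has rank $r+1$ and degree $d+a$. By duality $\cH_1^+$ has degree $d+a$ too. Define $M_i^+\subset M_i$ as the pre-image of $\cH_i^+$.

From $\bV M_1\subset M_0^+\subset M_0$ we get $pM_1\subset\bF M_0^+\subset M_1$, and
\[
\bF M_0^+/pM_1\simeq((\cP^\vee)^+)^{(q)} .
\]
This sub-bundle of $\cH_1$ has positive slopes, rank $r$ and degree $qa$. It lies in $\cH_1^+$, so $qa\le d+a$.

Suppose that equality holds. Then $\bF M_0^+=M_1^+$, and $\cH_1^+$ has rank $r$. The map $\cH_1^+\to\cL^{-1}$ vanishes, so $pM_1\subset M_1^+\subset\bV M_0$. Applying $\bV^{-1}$,
\[
\bF M_1\subset\bV^{-1}M_1^+\subset M_0 .
\]
The sub-bundle $\bV^{-1}M_1^+/pM_0$ of $\cH_0$ is an extension of $(\cH_1^+)^{(q)}$ by $\bF M_1/pM_0\simeq\cL^{-q}$. It has rank $r+1$ and degree $q(d+a)-qd=d+a$, so it equals $\cH_0^+$. Thus $\bT M_0^+=M_0^+$, and $B$ maps to $S_{bas}$.

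Conversely, suppose that $B$ maps to $S_{bas}$. After a finite covering, it lifts to some $\cN_\Lambda$. There $\mathcal{A}$ is isogenous to a constant abelian scheme, which proves the claim about monodromy. The lattices $M_0$ and $\bT M_0$ both lie in $\bV^{-1}M_1$, with quotients $\cL^{-q}$ and $\cL^{q^2}$. They are generically distinct, so $\bV^{-1}M_1\subset\Lambda_0$. Let $e=\deg(\Lambda_0/M_0)$. Then $\deg(\Lambda_0/\bT M_0)=q^2e$. Computing $\deg(\Lambda_0/\bV^{-1}M_1)$ in two ways gives
\[
e+qd=q^2e-q^2d,\qquad\text{so}\qquad e=\frac{qd}{q-1}.
\]
Since $\Lambda_0/M_0\simeq p\Lambda_0/pM_0$ is a sub-bundle of $\cH_0$, we have $e\le d+a$. This is the inequality $(q-1)a\ge d$.
\end{proof}

On the Fermat curves of a Picard modular surface, for example, $d=p^2-1$ and $a=p+1$.

\subsection{The split case}

Here $S_j$ is the locus where the connected part of $\mathfrak{G}$ has height greater than $j$, and $\Sigma=S_{bas}$. On $S_{j-1}$, the coefficient of $T^{q^j}$ in the series $[p](T)$ of the formal group is a section of $\cL^{q^j-1}$. By Drinfeld's deformation theory it cuts out $S_j$ as a smooth divisor \cite[II.1, III.4]{HT}. With $d=\deg\cL|_C$, adjunction gives
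\begin{equation}\label{genus}
\#\Sigma=(q^n-1)d,\qquad\deg\Omega^1_C=(2+q+\dots+q^{n-1})d .
\end{equation}
The curve $C$ is connected, by Lemma \ref{connected} below, whose proof uses only \S\ref{strata}.

\begin{prop}\label{split}
(i) If a curve $B$ in $S$ maps to $S_j$ but not to $S_{j+1}$, then $r=j$ and $a/d=q^{-1}+\dots+q^{-j}$.

(ii) On $C$, the composite $TC\otimes\cL\to\cP^\vee\to\cP^\vee/(\cP^\vee)^+$ vanishes precisely on $\Sigma$.
\end{prop}

\begin{proof}
(i) The operator $\bF$ acts semi-linearly on $\cP^\vee=M_0/\bV M_0$. At a point where the connected part of $\mathfrak{G}$ has height $h$, it is the sum of a bijective operator and one nilpotent Jordan block of size $h-1$. So on $S_j$ the kernel $\mathcal{K}_i$ of $\bF^i$ is a sub-bundle of rank $i$, for $i\le j$. For $1\le i<j$, $\bF$ induces isomorphisms
\[
(\mathcal{K}_{i+1}/\mathcal{K}_i)^{(q)}\simeq\mathcal{K}_i/\mathcal{K}_{i-1}.
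\]
If $j\ge1$ it also identifies $\mathcal{K}_1^{(q)}$ with $(\bF M_0\cap\bV M_0)/pM_0=\cL$. Hence $\mathcal{K}_i/\mathcal{K}_{i-1}$ has degree $q^{-i}d>0$.

On $\cP^\vee/\mathcal{K}_j$ the operator $\bF$ is generically bijective along $B$. The largest slope $s$ of this bundle therefore satisfies $qs\le s$, so $s\le0$. Thus $(\cP^\vee)^+=\mathcal{K}_j$.

(ii) At $x\in C-\Sigma$ we have $\mathfrak{G}_x=\mathfrak{G}_x^0\times F_\p/\mathcal{O}_{F_\p}$. The tangent line to $C$ consists of the deformations in which $\mathfrak{G}_x^0$ stays constant. Under the Kodaira--Spencer isomorphism it corresponds to the summand of $\cP^\vee$ on which $\bF$ is bijective. So the composite is non-zero at $x$.

By (\ref{genus}) its source has degree $-(1+q+\dots+q^{n-1})d$. By (i) its target has the larger degree $-(1+q^{-1}+\dots+q^{1-n})d$. It therefore vanishes at some point of $\Sigma$. The formal neighborhoods of the points of $\Sigma$, together with $\mathfrak{G}$, are all isomorphic, so it vanishes at each of them.
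\end{proof}

\begin{cor}\label{intrinsic}
Let $f:X\to X'$ be a finite \'etale map between the special fibers of simple Shimura schemes of rank one and dimension $n\ge2$. Then both are inert or both are split, and $q=q'$. In the split case $C$ and $\Sigma$ are the pre-images of a smooth curve $C_X$ and a finite set $\Sigma_X$ in $X$, and $f^{-1}(C_{X'})=C_X$, $f^{-1}(\Sigma_{X'})=\Sigma_X$.
\end{cor}

\begin{proof}
The maximum of $a/d$ over all curves is the same for $X$ and $X'$. It is $1/(q-1)$ in the inert case and $q^{-1}+\dots+q^{1-n}$ in the split case. Only the first is a $p$-adic unit, and each determines $q$. Proposition \ref{split} describes $C$ and $\Sigma$ in terms of the tangent bundle alone. They are therefore preserved by covering transformations and by $f$.
\end{proof}

\subsubsection{A Frobenius on the curve $C$}

In the split case, the quasi-isogeny
\[
p^{-1}\mathrm{Fr}_q^{\,n+1}:\mathfrak{G}\to\mathfrak{G}^{(q^{n+1})}
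\]
has height $0$. Together with its dual it defines a $\p$-isogeny with source $\mathcal{A}$, and so a morphism $\theta$ from $S$ to the moduli scheme. At the points of $\Sigma$ this quasi-isogeny is an isomorphism. Hence $\theta$ fixes $\Sigma$ pointwise, and maps $S$ and $C$ to themselves. On $C$ it is injective on points and $\theta^*\cL=\cL^{q^{n+1}}$, so it is purely inseparable of degree $q^{n+1}$.

A \emph{$\theta$-structure} on a local system of Lie algebras $\V$ on $C$ is an isomorphism $\V\simeq\theta^*\V$ which is the identity on the stalks at $\Sigma$. It is unique if it exists. The $\p$-isogeny above gives one on each $\g_\lambda$.

\begin{lem}\label{theta}
In the split case of Corollary \ref{intrinsic}, the pull-back of $f^*\g'_{\lambda'}$ to $C$ has a $\theta$-structure.
\end{lem}

\begin{proof}
The formulas (\ref{genus}) hold for $C_{X'}$ and $\Sigma_{X'}$, with a rational number $d>0$. Let $\gamma$ be the genus of $C_{X'}$. We claim that
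\begin{equation}\label{many}
\#\Sigma_{X'}>2\gamma+2 .
\end{equation}
If $q\ge5$ then $\#\Sigma_{X'}>3(2\gamma-2)$, which suffices. If $q=3$ then
\[
2d=2(2\gamma-2)-\#\Sigma_{X'}\in\Z,\qquad\#\Sigma_{X'}-(2\gamma-2)=(3^n-3)d/2 .
\]
The last number is at least $6$ if $n\ge3$. If $n=2$ then $5d=2\gamma-2$ is even, so $d=5d-2(2d)$ is even, and the number is again at least $6$.

By the Lefschetz formula and Weil's bound, two distinct maps of degree $m$ from a curve to $C_{X'}$ agree at no more than $m(2\gamma+2)$ points. By (\ref{many}), two finite \'etale maps of the same degree which agree on the pre-image of $\Sigma_{X'}$ are equal. The same holds for maps to $C'\subset S'$.

Let $c$ be a covering transformation of $C'\to C_{X'}$. Both $c\theta'$ and $\theta'c$ are a relative Frobenius followed by an isomorphism, and they agree on $\Sigma'$. So they are equal, and $\theta'$ descends to $C_{X'}$. By its uniqueness, so does the $\theta'$-structure of $\g'_{\lambda'}$.

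Let $h:C\to C_{X'}$ be the finite \'etale map induced by $f$. Both $h\theta$ and $\theta'h$ are a relative Frobenius followed by an \'etale map of degree $\deg h$, and they agree on $\Sigma$. So $h\theta=\theta'h$, and we may pull back the $\theta'$-structure.
\end{proof}

\section{Superrigidity in rank one}

\subsection{A connectedness lemma}

\begin{lem}\label{connected}
Let $\sZ$ be a normal integral scheme, and let $s:\sZ\to\sS$ be proper, surjective and generically finite. Then $s^{-1}(C)$ is connected, and $\pi_1(s^{-1}(C))\to\pi_1(\sZ)$ is surjective.
\end{lem}

\begin{proof}
The second assertion follows by applying the first to the connected finite \'etale coverings of $\sZ$.

Suitable powers of the Hasse invariants of \S\ref{strata} lift to sections $h_1,\dots,h_{n-1}$ of powers of $\omega$ on $\sS^*$. The curve $C$ is the common zero set of $p,h_1,\dots,h_{n-1}$. Let $\sZ^*$ be the normalization of $\sS^*$ in the function field of $\sZ$. Over $\sS$ the map $\sZ\to\sZ^*$ is proper with connected fibers. So it is enough to show that the pre-image of $C$ in $\sZ^*$ is connected.

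The ring $\bigoplus_{m\geq0}H^0(\sZ^*,\omega^m)$ is an excellent normal domain of dimension $n+2$. Its completion at the homogeneous maximal ideal is therefore a domain. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, the zero set of $n$ elements in the punctured spectrum of a complete local domain of dimension $n+2$ is connected. Apply this to $p,h_1,\dots,h_{n-1}$.
\end{proof}

\subsection{Hecke correspondences at $\p$}

Write $S_\C=\Gamma_S\backslash\sD$. Let $\Delta\subset SU(D,*)(F)$ consist of the elements which preserve the lattice and the level structure of $S_\C$ at all finite places other than $\p$. We identify it with its image in $H(F)$. It is $\{\infty,\p\}$-arithmetic, and $\Delta\cap\Gamma_S$ has finite index in $\Gamma_S$.

For $\delta\in\Delta$ put $\Gamma_\delta=\Gamma_S\cap\delta^{-1}\Gamma_S\delta$. The quotient $\Gamma_\delta\backslash\sD$ has two maps $s,t$ to $S_\C$, induced by the identity and by $\delta$, and it carries a $\p$-isogeny $\psi:s^*\mathcal{A}\to t^*\mathcal{A}$. The scheme of $\p$-isogenies with a bounded denominator is proper over $\sS$. Let $\sZ_\delta$ be the normalization of its irreducible component containing the image of $\Gamma_\delta\backslash\sD$. The maps $s,t$ and the $\p$-isogeny $\psi$ extend to $\sZ_\delta$, and Lemma \ref{connected} applies to $s$.

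\begin{prop}\label{hecke}
Let $\V$ be an $\ell$-adic local system of Lie algebras on $\sS$. In the inert case assume that it is constant on every $\cN_\Lambda$. In the split case assume that $\V|_C$ has a $\theta$-structure. Then $s^*\V\simeq t^*\V$ on $\sZ_\delta$, as local systems of Lie algebras, for every $\delta\in\Delta$.
\end{prop}

\begin{proof}
By Lemma \ref{connected} it is enough to find an isomorphism over $Z_0=s^{-1}(C)$. We pass to perfections, which does not affect local systems.

\emph{The inert case.} Take $x_0\in C$ in \S\ref{RZ}. For $\cN_{\Lambda'}\subset\cN_\Lambda$, the restriction map $H^0(\cN_\Lambda,\V)\to H^0(\cN_{\Lambda'},\V)$ is bijective. These spaces thus form a local system on the building, which is constant because the building is contractible. Compatible sections on the $\cN_\Lambda$ glue, so $\V$ is constant on $\cN$.

On the image of $\cN$, the sheaf $\V$ is therefore obtained by twisting a constant Lie algebra by the torsor $\cN$. The torsors $s^*\cN$ and $t^*\cN$ on $Z_0$ classify the $\p$-isogenies from $\mathcal{A}_{x_0}$ to $s^*\mathcal{A}$ and to $t^*\mathcal{A}$. Composition with $\psi$ identifies them, and hence identifies $s^*\V$ with $t^*\V$.

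\emph{The split case.} Since $\delta$ has reduced norm $1$, $\psi$ has height $0$ on $\mathfrak{G}$. Recall that a quasi-isogeny of height $0$ between one-dimensional formal groups over an algebraically closed field is an isomorphism. Let $z$ be a geometric point of $Z_0$.

If $s(z)\in\Sigma$, then $\psi_z$ is an isomorphism and $t(z)=s(z)$. Otherwise $\psi_z$ is $p^{-m}$ times an isomorphism on the \'etale quotient of $\mathfrak{G}$, for an integer $m$ which is locally constant on $Z_0-s^{-1}(\Sigma)$. The $\p$-isogeny defining $\theta^m$ has the same property, and also has height $0$. The two therefore differ by a quasi-isogeny of height $0$ on both the \'etale and the connected part, that is, by an isomorphism. Hence $t(z)=\theta^m(s(z))$.

Thus on each irreducible component of $Z_0$ we have $t=\theta^m\circ s$, where we take $m=0$ if the component lies over $\Sigma$. The $\theta$-structure gives an isomorphism $s^*\V\simeq t^*\V$ on that component. Two components meeting outside $s^{-1}(\Sigma)$ have the same $m$. At a point of $s^{-1}(\Sigma)$, each of these isomorphisms is the identity. So they glue.
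\end{proof}

\subsection{Proof of Theorem A(iii)}

Choose $\ell$ at which the level of $\sX'$ is small. As in \S\ref{higher}, extend $\V=f^*\g'_{\lambda'}$ to $\sX$, and let $\rho$ be the homomorphism (\ref{rho}).

We claim that the pull-back of $\V$ to $\sS$ satisfies the hypothesis of Proposition \ref{hecke}. In the split case this is Lemma \ref{theta}. In the inert case, consider an $\cN_\Lambda$ of positive dimension. By the Lefschetz theorem it contains the perfection of a smooth projective curve $B$ whose fundamental group surjects onto that of $\cN_\Lambda$. By Proposition \ref{inert}, $a/d=1/(q-1)$ on $B$. A finite covering of $B\to X'$ lifts to $S'$, with the same value of $a/d$. By Corollary \ref{intrinsic}, $S'$ is inert and $q'=q$. Proposition \ref{inert} for $S'$ now shows that $\V$ has finite monodromy on $B$. The monodromy group of $\g'_{\lambda'}$ is torsion-free, so $\V$ is constant on $B$, hence on $\cN_\Lambda$.

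Restrict the conclusion of Proposition \ref{hecke} to $\Gamma_\delta\backslash\sD$. For every $\delta\in\Delta$ we get an automorphism $\tilde\rho(\delta)$ of the Lie algebra $\Lie H'_{\lambda'}$ such that
\[
\rho(\delta\gamma\delta^{-1})=\tilde\rho(\delta)\,\rho(\gamma)\,\tilde\rho(\delta)^{-1}\qquad(\gamma\in\Gamma_\delta).
\]
Every subgroup of finite index in $\Gamma$ has Zariski dense image under $\rho$, and this image has trivial centralizer in $\Aut(\Lie H'_{\lambda'})$. So $\tilde\rho(\delta)$ is determined by the validity of this identity on any subgroup of finite index. It follows that $\tilde\rho$ is a homomorphism, and that it agrees with $\rho$ on $\Delta\cap\Gamma_S$.

The group $H$ has real rank $1$ and is quasi-split at $\p$. So Theorem \ref{margulis} applies to the subgroup of finite index in $\Delta$ which $\tilde\rho$ maps to $H'_{\lambda'}$. We get $\lambda$ and an isomorphism $H_\lambda\simeq H'_{\lambda'}$ inducing $\rho$ on a normal subgroup of finite index in $\Gamma$. By the triviality of the centralizer, it induces $\rho$ on all of $\Gamma$. By (\ref{pi1}), $\g_\lambda\simeq f^*\g'_{\lambda'}$ on $X$, and Theorem \ref{criterion} applies. \qed

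\subsection{Proof of Theorem A(i)}

Let $f:X\simeq X'$. If one of the two schemes has rank at least $2$, apply part (ii) to $f$ or to $f^{-1}$. Otherwise apply part (iii). The resulting finite \'etale morphism has degree $1$, so it is an isomorphism.

It remains to see that an automorphism of $\sX$ which is trivial on $X$ is trivial. It has finite order, because $\Gamma$ has finite index in its normalizer in $\Aut(\sD)$. Suppose that it is congruent to the identity modulo $p^m$ but not modulo $p^{m+1}$, where $m\ge1$. Since $p$ is odd, the binomial formula shows that its $j$-th power is not congruent to the identity modulo $p^{m+v_p(j)+1}$, for any $j\ge1$. This contradicts the finiteness of its order. \qed

\begin{thebibliography}{SGA2}

\bibitem[Bo]{Bo} G. Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, thesis, Harvard (2015), arXiv:1507.05922.

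\bibitem[Ca-Sc]{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

\bibitem[Cho]{Cho} S. Cho, \emph{The basic locus of the unitary Shimura variety with parahoric level structure, and special cycles}, arXiv:1807.09997.

\bibitem[DA-vH]{DvH} M. D'Addezio, P. van Hoften, \emph{Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.

\bibitem[dS-G]{dSG} E. de Shalit, E. Z. Goren, \emph{On the bad reduction of certain $U(2,1)$ Shimura varieties}, arXiv:1703.05720.

\bibitem[El]{El} N. Elkies, \emph{The Klein quartic in number theory}, in: The Eightfold Way, MSRI Publ. 35 (1999).

\bibitem[Et]{Et} J.-Y. \'Etesse, \emph{Descente \'etale des $F$-isocristaux surconvergents et rationalit\'e des fonctions $L$ de sch\'emas ab\'eliens}, Ann. Sci. \'ENS 35 (2002).

\bibitem[Fa-Ch]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer (1990).

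\bibitem[G-H-N]{GHN} U. G\"ortz, X. He, S. Nie, \emph{Fully Hodge--Newton decomposable Shimura varieties}, Peking Math. J. 2 (2019).

\bibitem[Ha-Ta]{HT} M. Harris, R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151 (2001).

\bibitem[Ih]{Ih} Y. Ihara, \emph{On modular curves over finite fields}, in: Discrete subgroups of Lie groups and applications to moduli (Bombay, 1973), Oxford (1975).

\bibitem[Ke1]{Ke1} K. Kedlaya, \emph{Full faithfulness for overconvergent $F$-isocrystals}, in: Geometric aspects of Dwork theory, de Gruyter (2004).

\bibitem[Ke2]{Ke2} K. Kedlaya, \emph{Fourier transforms and $p$-adic ``Weil II''}, Compositio Math. 142 (2006).

\bibitem[Ke3]{Ke3} K. Kedlaya, \emph{\'Etale and crystalline companions, I}, \'Epijournal G\'eom. Alg\'ebrique 6 (2022).

\bibitem[Ki1]{Ki1} M. Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).

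\bibitem[Ki2]{Ki2} M. Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. 30 (2017).

\bibitem[Kr]{Kr} R. Krishnamoorthy, \emph{Rank 2 local systems, Barsotti--Tate groups, and Shimura curves}, arXiv:1711.04797.

\bibitem[La]{La} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[MP]{MP} K. Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'ENS 52 (2019).

\bibitem[Ma]{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer (1991).

\bibitem[Pos]{Pos} \emph{Positivity of Hodge bundles and rigidity of modular morphisms in positive characteristic}, preprint, arXiv:2612.10067.

\bibitem[Ra-Zi]{RZ} M. Rapoport, Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141 (1996).

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224 (1971).

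\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland (1968).

\bibitem[Ti-Xi]{TX} Y. Tian, L. Xiao, \emph{On Goren--Oort stratification for quaternionic Shimura varieties}, Compositio Math. 152 (2016).

\bibitem[Va-Zi]{VZ} A. Vasiu, Th. Zink, \emph{Purity results for $p$-divisible groups and abelian schemes over regular bases of mixed characteristic}, Doc. Math. 15 (2010).

\bibitem[Vo]{Vo} I. Vollaard, \emph{The supersingular locus of the Shimura variety for $GU(1,s)$}, Canad. J. Math. 62 (2010).

\bibitem[Vo-We]{VW} I. Vollaard, T. Wedhorn, \emph{The supersingular locus of the Shimura variety of $GU(1,n-1)$ II}, Invent. Math. 184 (2011).

\bibitem[Wo]{Wo} D. Wortmann, \emph{The $\mu$-ordinary locus for Shimura varieties of Hodge type}, arXiv:1310.6444.

\bibitem[Xia]{Xi} J. Xia, \emph{On the deformation of a Barsotti--Tate group over a curve}, arXiv:1303.2954.

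\bibitem[Yu]{Yu} X. Yuan, \emph{Positivity of Hodge bundles of abelian varieties over some function fields}, arXiv:1808.03960.

\bibitem[Zh]{Zh} X. Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).

\end{thebibliography}

\end{document}
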